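\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
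\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\aug}{aug}

\title{The noetherian problem for the Brauer category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sam and Snowden proved that the Brauer category over the complex numbers is noetherian. We determine all commutative rings and all parameters for which this holds. Over a field, it fails exactly when the characteristic is positive and the parameter lies in the prime field. It follows that the twisted commutative algebra $\Sym(\Sym^2)$ is not noetherian in any positive characteristic. We also show that the group algebra of the finitary symmetric group has an infinite ascending chain of two-sided ideals in every positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Brauer category $\fG=\fG_{\bk}(\delta)$ is attached to a commutative ring $\bk$ and an element $\delta\in\bk$. Its objects are finite sets and its morphisms are linear combinations of perfect matchings. A finitely generated representation of $\fG$ can have infinite length, so one of the first things to ask is whether its subrepresentations are finitely generated. When this is always the case, the category $\Mod_{\fG}$ of representations is called {\bf locally noetherian}. Sam and Snowden proved that this holds for $\bk=\bC$ and every $\delta$ \cite[Theorem~5.9]{SS}. In this paper we settle the question for every pair $(\bk,\delta)$.

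\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\bk$ be a commutative ring and let $\delta\in\bk$. Then $\Mod_{\fG}$ is locally noetherian if and only if $\bk$ is noetherian and $\delta^p-\delta$ is a unit of $\bk/p\bk$ for every prime number $p$.
\end{theorem}

The condition at $p$ is vacuous if $p$ is invertible in $\bk$. Thus the theorem of Sam and Snowden extends to all noetherian $\bQ$-algebras. It fails over $\bZ$ for every $\delta$. Over a field of characteristic $p>0$ it holds precisely when $\delta\notin\bF_p$.

The upwards Brauer category $\fU$, also known as $\mathbf{FIM}$, has the same modules as the twisted commutative algebra (tca) $\Sym(\Sym^2)$. Nagpal, Sam, and Snowden \cite{NSS} proved that this tca is noetherian in characteristic~$0$, and asked whether the same is true in characteristic~$p$. It is not.

\begin{corollary}\label{cor:fim}
Over a field of positive characteristic, $\Mod_{\fU}$ is not locally noetherian. In particular, in every positive characteristic there is a finitely generated tca that is not noetherian.
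\end{corollary}

One might still hope for the ascending chain condition on ideals. The submodules of $\bP_0=\Hom_{\fG}(\emptyset,-)$ correspond to the tensor ideals of $\fG$, or equivalently of Deligne's category for the orthogonal group \cite[Theorem~3.1.1]{Co1}. A closely related question concerns the finitary symmetric group $\fS_\infty=\bigcup_n\fS_n$. Formanek and Lawrence \cite{FL} proved that in characteristic~$0$ its group algebra satisfies the ascending chain condition on two-sided ideals.

\begin{theorem}\label{thm:ideals}
Let $\bk$ be a field of characteristic $p>0$.
\begin{enumerate}
\item[(a)] If $p$ is odd and $\delta\in\bF_p$, then $\fG$ has an infinite strictly ascending chain of tensor ideals.
\item[(b)] For every $p$, the algebra $\bk[\fS_\infty]$ has an infinite strictly ascending chain of two-sided ideals.
\end{enumerate}
\end{theorem}

\subsection{The main idea}

Let $A$ be the tca $\Sym(\Sym^2)$. In characteristic $p$, Nakayama's lemma fails for $A$ in a strong way. We find quotients $A\to B\to C=A/\fc$, with $C$ non-zero in all even degrees, and a principal ideal $J\subset B$, generated by a non-zerodivisor, such that $\fc J=J$ in large degrees. The generator of $J$ comes from a Steinberg module.

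Now $A$ is a Hopf algebra, so it acts diagonally on $B\boxtimes C$ and $J\boxtimes C$. The spaces of generators of these two modules are $B/\fc B$ and $J/\fc J$. Hence the second module is finitely generated and the first is not. But the first embeds in a shift of the second.

\subsection{Relation to previous work}

\begin{itemize}
\item Ganapathy \cite{Ga1,Ga2} constructed non-noetherian $\GL$-algebras in every positive characteristic. These are not the same as tca's in characteristic $p$. As he points out in \cite{Ga1}, his chain is built from Frobenius twists, which vanish on the tca side, so it does not decide the question for $\mathbf{FIM}$. To our knowledge, no finitely generated non-noetherian tca over a field was known.

\item Brundan, Savage, and Webster \cite{BSW}, working over algebraically closed fields of characteristic $\ne2$, conjecture that cyclotomic Brauer categories are locally noetherian. The Brauer category is the case of level one, so Theorem~\ref{thm:main} shows that this fails in every odd characteristic.

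\item When $\bk$ is a field and $\delta$ is not in the image of $\bZ$, Theorem~\ref{thm:main} is essentially known. The Gram matrix argument in \S\ref{ss:generic} goes back to K\"onig and Xi \cite{KX}; see also \cite{HK}. In \S\ref{ss:integer} we use the theorem of Sam and Snowden, a boundedness argument from \cite{NSS}, and a form of the self-splitting property of Deligne's categories from \cite{Co2}.

\item The use of Steinberg modules to split exact sequences is standard. Our algebra $C$ comes from the quotient of the category of tilting modules for $\SL_2$ that underlies the higher Verlinde category $\mathrm{Ver}_{p^2}$ of \cite{BEO,Co2}.

\item Coulembier, Etingof, and Ostrik \cite{CEO} study all tensor ideals of tilting modules for quantum groups of rank two, and find that type $B_2$ is already complicated; compare \cite{Lu}. Through reduction modulo $p$, their analysis bears on the single value $\delta=-4$, and we claim no priority for that case. The operators behind Theorem~\ref{thm:ideals} reflect the failure of the first fundamental theorem for supergroups in characteristic $p$, which was discovered in \cite{CEKO}. The maximal ideals of $\bk[\fS_\infty]$ are classified in \cite{BK,Co3}.
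\end{itemize}

\subsection{Open problems}

Our proof of Theorem~\ref{thm:ideals}(a) does not cover $p=2$. There we show that some finitely generated $\fG$-module is not noetherian, but not that $\bP_0$ is such a module. Our methods also leave open the noetherian problem in characteristic~$0$ for general tca's and for cyclotomic Brauer categories.

\subsection{Outline}

In \S\ref{sec:prelim} we set up notation and define the product $\boxtimes$. In \S\ref{sec:absorb} we prove the identity on which all of the counterexamples rest. The two directions of Theorem~\ref{thm:main} are proved in \S\ref{sec:neg} and \S\ref{sec:pos}. Theorem~\ref{thm:ideals} is proved in \S\ref{sec:ideals}.

\section{Modules over the Brauer category}\label{sec:prelim}

\subsection{Definitions}

For finite sets $S$ and $T$, the $\bk$-module $\Hom_{\fG}(S,T)$ is free on the perfect matchings of $S\amalg T$, which we call {\bf diagrams}. Diagrams are composed by stacking, and each closed loop is replaced by a factor $\delta$. A diagram is {\bf upwards} if no edge has both ends in $S$. The upwards diagrams span a subcategory $\fU$ that does not depend on $\delta$. A {\bf module} over $\fG$ or $\fU$ is a $\bk$-linear functor to $\bk$-modules. Put $\bP_m=\Hom_{\fG}([m],-)$. The {\bf shift} of a module $M$ is the module $(\Sigma M)(S)=M(S\amalg\{*\})$.

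We use the following facts without further comment.
\begin{itemize}
\item A $\fG$-module is finitely generated if and only if it is finitely generated over $\fU$. Indeed, $\bP_m$ is generated over $\fU$ in degrees $\le m$.
\item The shift preserves finite generation over $\fG$ and over $\fU$. Indeed, $\Sigma\bP_m\cong\bP_{m+1}$, and the modules $\bP'_m=\Hom_{\fU}([m],-)$ satisfy $\Sigma\bP'_m\cong(\bP'_{m-1})^{\oplus m}\oplus\bP'_{m+1}$.
\item A strictly ascending chain remains so after a field extension.
\end{itemize}

\subsection{The algebra of matchings}

Put $A=\bP_0$, so that $A(S)$ is free on the perfect matchings of $S$. Disjoint union gives a product $A(S)\otimes A(T)\to A(S\amalg T)$. With this product $A$ is the tca $\Sym(\Sym^2)$, and $A$-modules are the same as $\fU$-modules. Let $\omega\in A([2])$ be the single edge. A {\bf relabeling} of an element of a module is its image under a bijection of finite sets.

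For a $\fU$-module $M$, let $\omega M$ be the submodule spanned by the relabelings of the elements $\omega x$. If each $M(S)$ is a finitely generated $\bk$-module, then $M$ is finitely generated if and only if $M/\omega M$ vanishes in large degrees.

A permutation of $[m]$ is a matching of two copies of $[m]$. We thus get a linear map $\bk[\fS_m]\to A([2m])$, written $f\mapsto\br{f}$. For $\sigma,\tau\in\fS_m$, the element $\br{\sigma f\tau}$ is a relabeling of $\br{f}$. Up to relabeling, $\br{f\otimes g}=\br{f}\br{g}$ and $\br{1^{\otimes m}}=\omega^m$.

\subsection{Tautological modules}

Let $V$ be a free $\bk$-supermodule of finite rank with a perfect even supersymmetric bilinear form. In characteristic~$2$ we ignore the grading and take any perfect symmetric form. Then $T_V(S)=V^{\otimes S}$ is a module over $\fG(\delta_V)$, where $\delta_V$ is the superdimension of $V$. Let $B_V=A/\fa_V$ be the submodule generated by $1\in T_V(\emptyset)$. The product on $B_V$ is the tensor product of tensors.

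The form identifies $V^{\otimes 2m}$ with $\End(V^{\otimes m})$, and the image of $\br{f}$ with the action of $f$. In particular, $\br{f}\in\fa_V$ if $f$ acts by zero on $V^{\otimes m}$. If $W\subset V$ is an orthogonal direct summand then $\fa_V\subset\fa_W$, as one sees by projecting onto $W$.

\subsection{Adding parameters}

Let $M$ be a $\fG(\delta_1)$-module and let $N$ be a $\fG(\delta_2)$-module. Put
\[
(M\boxtimes N)(S)=\bigoplus_{S=S_1\amalg S_2}M(S_1)\otimes N(S_2).
\]
For a diagram $\alpha\colon S\to T$ and $x\otimes y\in M(S_1)\otimes N(S_2)$, define
\[
\alpha(x\otimes y)=\sum\alpha_1x\otimes\alpha_2y,
\]
where the sum is over all ways to write $\alpha$ as a disjoint union of diagrams $\alpha_i\colon S_i\to T_i$. We think of such a decomposition as a coloring of the edges of $\alpha$ with two colors.

Colorings of two stacked diagrams that agree on the middle row are the same as colorings of the resulting paths and loops. Each loop therefore contributes $\delta_1+\delta_2$, and so $M\boxtimes N$ is a $\fG(\delta_1+\delta_2)$-module. Its $\fU$-module structure depends only on those of $M$ and $N$, and is given by
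\begin{equation}\label{eq:leibniz}
\omega(x\otimes y)=\omega x\otimes y+x\otimes\omega y.
\end{equation}
For an orthogonal direct sum we have $T_{V\oplus W}=T_V\boxtimes T_W$.

\section{An absorption identity}\label{sec:absorb}

\subsection{Tilting modules}

Let $Y$ be an $\bF_p$-vector space of dimension $n\ge2$, and let $G=\GL(Y)$, regarded as an algebraic group. Put $\rho=(n-1,\ldots,1,0)$. The Steinberg module $\St_r$ is the induced module of highest weight $(p^r-1)\rho$. It is simple, and is self-dual up to a power of the determinant. Recall that a $G$-module is {\bf tilting} if it and its dual have good filtrations. We need the following standard facts.
\begin{enumerate}
\item[(T1)] The map $\bF_p[\fS_m]\to\End_G(Y^{\otimes m})$ is surjective, and the dimension of the target is the same as in characteristic~$0$ \cite{DP}.
\item[(T2)] Every extension of tilting modules splits \cite[\S II.E]{Ja}.
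\item[(T3)] If $\lambda$ is a $p$-regular partition of $a$ with at most $n$ rows, then the indecomposable tilting module of highest weight $\lambda$ is a summand of $Y^{\otimes a}$ \cite{BrK}. In particular, $\St_r$ is a summand of a tensor power of $Y$.
\item[(T4)] If $M$ is a finite dimensional $G$-module, then $\St_r\otimes M$ is tilting for $r\gg0$.
\end{enumerate}
For (T4), note that $\St_r\otimes M$ is induced from the module $(p^r-1)\rho\otimes M$ over a Borel subgroup, all of whose weights are dominant when $r$ is large. It therefore has a good filtration, by Kempf's vanishing theorem. The same applies to its dual.

\subsection{The identity}

\begin{proposition}\label{prop:absorb}
Let $\epsilon\in\End_G(Y^{\otimes b})$ be an idempotent that fixes $y^{\otimes b}$ for some non-zero $y\in Y$, and put $d=nb$. Then there is a non-zero idempotent $z\in\End_G(Y^{\otimes a})$, for some $a$, such that $z\otimes1^{\otimes d}$ belongs to the two-sided ideal of $\End_G(Y^{\otimes(a+d)})$ generated by $z\otimes\epsilon\otimes1^{\otimes(d-b)}$.
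\end{proposition}

\begin{proof}
Put $M=Y^{\otimes d}$ and $M'=\epsilon(Y^{\otimes b})\otimes Y^{\otimes(d-b)}$, a summand of $M$. We claim that every composition factor $L$ of $M$ occurs in $M'$. The highest weight of $L$ is a partition $\mu$ of $nb$ with at most $n$ rows, and so $\mu_1\ge b$. The module $\epsilon(Y^{\otimes b})$ contains the submodule generated by $y^{\otimes b}$, which is the divided power $\Gamma^bY$. By Pieri's rule, the character of $\Gamma^bY\otimes Y^{\otimes(d-b)}$ is a sum of Schur polynomials that includes $s_\mu$. This proves the claim.

By (T4), we can choose $r$ such that $\St_r\otimes L$ is tilting for every composition factor $L$ of $M$. By (T2), the module $\St_r\otimes M$ is the direct sum of the $\St_r\otimes L$, taken with multiplicity, and similarly for $\St_r\otimes M'$. The claim now shows that $\St_r\otimes M$ is a summand of a direct sum of copies of $\St_r\otimes M'$. Its identity map is thus a sum of maps that factor through $\St_r\otimes M'$. By (T3), we can take $z$ to be an idempotent with image $\St_r$.
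\end{proof}

Declaring $Y$ to be odd twists the action of $\fS_m$ on $Y^{\otimes m}$ by the sign character. This does not change the image of the group algebra, so everything above applies to odd spaces as well.

\section{Failure of noetherianity}\label{sec:neg}

\emph{In this section $\bk=\bF_p$, where $p$ is any prime, and $\delta$ is any element of $\bF_p$.}

\subsection{Two quotients of $A$}

Let $Y_0$ be a symplectic plane, placed in odd degree, so that $\delta_{Y_0}=-2$. Choose a space $Y$ that has $Y_0$ as an orthogonal summand and satisfies $\delta_Y=\delta+2$. For $p$ odd, take a purely odd symplectic space of suitable dimension. For $p=2$, take either $Y_0$ or the orthogonal sum of $Y_0$ and a line. Put $B=B_Y$. This is a $\fG(\delta+2)$-module.

Put $b=p^2-1$, and let $\St$ be the module $\St_2$ for $\GL(Y_0)$. It is a summand of $Y_0^{\otimes b}$ that contains the highest weight vector. By (T1), some $\epsilon\in\bF_p[\fS_b]$ acts on $Y_0^{\otimes b}$ as a projection onto $\St$. Replacing $\epsilon$ by a power, we may assume that it is an idempotent of $\bF_p[\fS_b]$.

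An element of $A(S)$ defines a map $\bk\to Y_0^{\otimes S}$ of $\SL_2$-modules. Let $\fc(S)$ be the set of elements for which this map factors through $\St\otimes W$ for some finite dimensional $\SL_2$-module $W$. Then $\fc$ is a $\fG(-2)$-submodule of $A$. Put $C=A/\fc$.

\begin{lemma}\label{lem:C}
We have $\fa_Y\subset\fc$ and $\br{\epsilon}\in\fc$. On the other hand, $\omega^m\notin\fc$ for all $m\ge0$.
\end{lemma}

\begin{proof}
We have $\fa_Y\subset\fa_{Y_0}\subset\fc$, and the map defined by $\br{\epsilon}$ factors through $\St\otimes\St^*$. Suppose that $\omega^m\in\fc$. There is a diagram that carries $\omega^m$ to $\omega$ without forming a loop, and so $\omega\in\fc$. By duality, $Y_0$ is then a summand of a module of the form $\St\otimes W$.

Extend scalars to $\bF_{p^2}$, and restrict to the group of unipotent upper triangular matrices in $\SL_2(\bF_{p^2})$. The Steinberg module is free over this $p$-group, and therefore so is $Y_0$. This is impossible, since the group has order $p^2>2$.
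\end{proof}

Apply Proposition~\ref{prop:absorb} to $Y$ and the action of $\epsilon$, and lift the resulting idempotent to an element $z\in\bF_p[\fS_a]$. Then $\br{z}\ne0$ in $B$. By (T1), the following holds in $B$ for all $m\ge d$:
\begin{equation}\label{eq:absorb}
\br{z}\omega^m\ \text{ is a linear combination of relabelings of }\ \br{z}\br{\epsilon}\omega^{m-b}.
\end{equation}
Let $J\subset B$ be the $\fU$-submodule generated by $\br{z}$.

\subsection{The counterexample}

Consider the $\fG(\delta)$-module $B\boxtimes C$ and its $\fU$-submodule $J\boxtimes C$.

\begin{lemma}\label{lem:big}
The module $B\boxtimes C$ is not finitely generated.
\end{lemma}

\begin{proof}
Since $\fa_Y\subset\fc$, there is a quotient map $B\to C$, which we write as $x\mapsto\bar x$. Define a map $B\boxtimes C\to C$ by sending $x\otimes y\in B(S_1)\otimes C(S_2)$ to $(-1)^{|S_2|/2}\bar xy$. This map is surjective, and it kills $\omega(B\boxtimes C)$ by \eqref{eq:leibniz}. By Lemma~\ref{lem:C}, its target is non-zero in every even degree.
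\end{proof}

\begin{lemma}\label{lem:small}
The $\fU$-module $J\boxtimes C$ is finitely generated.
\end{lemma}

\begin{proof}
Let $Q=(J\boxtimes C)/\omega(J\boxtimes C)$. By \eqref{eq:leibniz}, we have $xw\otimes y=(-1)^tx\otimes wy$ in $Q$ whenever $x\in J$, $y\in C$, and $w\in A$ has degree $2t$. Thus $Q$ is spanned by the relabelings of the elements $\br{z}\omega^m\otimes1$. For $m\ge d$, such an element is, by \eqref{eq:absorb}, a linear combination of relabelings of
\[
\br{z}\br{\epsilon}\omega^{m-b}\otimes1=\pm\br{z}\omega^{m-b}\otimes\br{\epsilon}.
\]
This is zero because $\br{\epsilon}\in\fc$. Hence $Q$ vanishes in large degrees.
\end{proof}

\begin{theorem}\label{thm:neg}
Over any field of characteristic $p$, and for any $\delta\in\bF_p$, the category $\Mod_{\fG}$ is not locally noetherian.
\end{theorem}

\begin{proof}
It suffices to work over $\bF_p$. Let $M$ be the $\fG$-submodule of $B\boxtimes C$ generated by $J\boxtimes C$. By Lemma~\ref{lem:small}, both $M$ and $\Sigma^{2a}M$ are finitely generated. Consider the map
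\[
B\boxtimes C\to\Sigma^{2a}M,\qquad x\otimes y\mapsto\br{z}x\otimes y,
\]
where $\br{z}$ is placed on the $2a$ added points. A diagram acts on a shift with identity strands at the added points, so this is a map of $\fG$-modules. It is injective, because multiplication by $\br{z}$ on $B\subset T_Y$ is the tensor product with a non-zero tensor. By Lemma~\ref{lem:big}, its image is not finitely generated.
\end{proof}

Corollary~\ref{cor:fim} follows by restricting this example to $\fU$.

\section{The noetherian cases}\label{sec:pos}

\subsection{Reductions}

If $\Mod_{\fG}$ is locally noetherian, then $\bk$ is noetherian, as one sees from the submodules $I\bP_0$ for ideals $I\subset\bk$. Local noetherianity passes from $\bk$ to its quotients. If $\delta^p-\delta$ is not a unit of $\bk/p\bk$, then some quotient of $\bk$ is a field of characteristic $p$ in which $\delta\in\bF_p$. Thus Theorem~\ref{thm:neg} shows that the conditions of Theorem~\ref{thm:main} are necessary.

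Now assume these conditions. They are inherited by quotients of $\bk$. By noetherian induction, we may assume:
\begin{enumerate}
\item[$(*)$] Every finitely generated $\fG$-module that is killed by a non-zero element of $\bk$ is noetherian.
\end{enumerate}
If $ab=0$ with $a,b\ne0$, then $(*)$ applies to $aM$ and $M/aM$ for every finitely generated $M$, and we are done. We may therefore assume that $\bk$ is a domain. Let $K$ be its fraction field. In this section, ``torsion'' means $\bk$-torsion. There are two cases, according to whether $\delta$ lies in the image of $\bZ$.

\subsection{Non-integral parameter}\label{ss:generic}

Suppose that $\delta$ is not in the image of $\bZ$. Let $D_m$ be the quotient of $\bP_m$ by the span of the diagrams with fewer than $m$ through strands. Then $D_m([n])$ is a free right $\bk[\fS_m]$-module. A basis is given by upwards diagrams $u_1,\ldots,u_r$, one for each possible set of horizontal edges.

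For a $\bk[\fS_m]$-module $W$, put $\Delta(W)=D_m\otimes_{\bk[\fS_m]}W$. This is an exact functor of $W$. Filtering $\bP_m$ by the number of through strands gives quotients that are finite direct sums of modules $D_l$. It is therefore enough to show that each $D_m$ is noetherian.

\begin{lemma}\label{lem:gram}
Over $K$, every submodule $N$ of $D_m$ equals $\Delta(N([m]))$.
\end{lemma}

\begin{proof}
Fix $n=m+2t$, and let $u_i^*\colon[n]\to[m]$ be the reflection of $u_i$. Consider the map
\[
\Phi\colon D_m([n])\to K[\fS_m]^{\oplus r},\qquad x\mapsto(u_i^*x)_i.
\]
In the bases of diagrams, its diagonal entries are $\delta^t$, and every other entry is zero or a smaller power of $\delta$. Thus $\det\Phi$ is a monic polynomial in $\delta$ with integer coefficients.

For $\delta\in\bC\setminus\bZ$, the complex Brauer algebra $\End_{\fG}([n])$ is semi-simple \cite{We}. Let $I$ be its ideal spanned by the diagrams with at most $m$ through strands. Then $I\cdot D_m([n])=D_m([n])$, while $\ker\Phi$ is a submodule killed by $I$. Semi-simplicity gives $\ker\Phi=0$. Hence all complex roots of the polynomial $\det\Phi$ are integers, and so $\Phi$ is invertible over $K$.

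Put $L=N([m])$. Then $N$ contains $\Delta(L)$, and $\Phi$ embeds $N([n])$ into $L^{\oplus r}$. This space has the same dimension as $\Delta(L)([n])$.
\end{proof}

Now let $N\subset D_m$ be a submodule over $\bk$, and put $L=N([m])$ and $W=\bk[\fS_m]/L$. By the lemma, $N/\Delta(L)$ lies in the torsion submodule of $\Delta(W)$. That submodule is $\Delta(W_{\rm tors})$, which is noetherian by $(*)$. Thus $N$ is finitely generated.

\subsection{Integral parameter}\label{ss:integer}

Suppose that $\delta$ is the image of an integer. Then $\delta^p-\delta$ is both zero and a unit in $\bk/p\bk$, for every $p$. Hence $\bk$ is a $\bQ$-algebra. We need two lemmas. We write $\otimes$ for the monoidal structure on the additive Karoubian envelope of $\fG$, and $T^*$ for the dual of an object $T$.

\begin{lemma}\label{lem:split}
Given $d$, there is a non-zero object $T$ in the envelope of $\fG_{\bQ}(\delta)$ with the following property. If $f$ is a morphism over $K$ between direct sums of objects $[n]$ with $n\le d$, then $f'=1_T\otimes f$ satisfies $f'gf'=f'$ for some $g$.
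\end{lemma}

\begin{proof}
We use the standard modules $\Delta_\mu$, simple modules $L_\mu$, and indecomposable projectives $P_\mu$ of \cite[\S\S4--5]{SS}. These are indexed by partitions and are defined over $\bQ$. We recall the following facts.
\begin{itemize}
\item We have $\dim\Hom(P_\mu,M)=[M:L_\mu]$. The module $P_\mu$ has a standard filtration in which $\Delta_\nu$ occurs $[\Delta_\nu:L_\mu]$ times \cite{SS}.
\item The shift $\Sigma\Delta_\nu$ is filtered by the $\Delta_\mu$ for which $\mu$ is obtained from $\nu$ by adding or removing a box \cite{DWH}.
\item If $[\Delta_\nu:L_\mu]\ne0$, then $\nu\subset\mu$ and
\begin{equation}\label{eq:content}
\sum_{(i,j)\in\mu/\nu}\bigl(2(j-i)+\delta-1\bigr)=0,
\end{equation}
where $(i,j)$ is the box in row $i$ and column $j$. This equation compares the scalars by which the central element $\sum_{i<j}(s_{ij}-e_{ij})$ of the Brauer algebra acts in degree $|\mu|$ \cite{Na,DWH}.
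\end{itemize}

Let $\lambda$ be the rectangle with $r$ rows and $c$ columns, where $c\gg r\gg d+|\delta|$. Say that $\mu$ is \emph{near} if it differs from $\lambda$ in at most $d$ boxes. Let $\mu$ be near and let $\nu\subsetneq\mu$. At most $d$ boxes of $\mu/\nu$ lie below row $r$. Each contributes to \eqref{eq:content} a negative amount that is bounded independently of $c$. A non-empty row of $\mu/\nu$ among the first $r$ rows is a terminal segment of a row of $\mu$, and so it contributes at least $c-d-2r+\delta$. Thus the sum in \eqref{eq:content} is positive if there is such a row, and negative otherwise.

It follows that, for near $\mu$, the multiplicity $[\Delta_\nu:L_\mu]$ is $1$ for $\nu=\mu$ and $0$ for all other $\nu$. Hence the $\Delta_\mu$ with $\mu$ near are projective, their endomorphisms are scalars, and there are no non-zero maps between distinct ones. Their finite direct sums therefore form a semi-simple category, over $\bQ$ and over $K$.

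Let $T$ represent $\Delta_\lambda$. For $n\le d$, the module $\Hom(T\otimes[n],-)=\Sigma^n\Delta_\lambda$ lies in this semi-simple category. The result follows.
\end{proof}

\begin{lemma}\label{lem:bounded}
Let $T$ be a non-zero object in the envelope of $\fG_{\bQ}(\delta)$. Let $F$ be a finitely generated $\fG$-module over a noetherian $\bQ$-algebra $\bk'$. Then every submodule $R\subset F$ with $R(T^*\otimes-)=0$ is finitely generated.
\end{lemma}

\begin{proof}
The tensor ideal of $\fG_{\bQ}(\delta)$ generated by $T^*$ acts by zero on $R$. Its morphisms from $S$ to $S'$ are given by $\fb(S\amalg S')$, for a non-zero ideal $\fb$ of $A$.

Over $\bQ$, the algebra $A$ is the multiplicity-free sum of the Specht modules of shape $2\lambda$. The ideal generated by the component $2\lambda$ contains the component $2\mu$ for every $\mu\supset\lambda$ \cite{Ab}. Hence there is an $r$ such that no partition occurring in $A/\fb$ contains the square of side $r+1$. Let $\mu$ be a partition of $n$ that contains this square. By the branching rule, the central idempotent of $\bQ[\fS_n]$ attached to $\mu$ kills $(A/\fb)([n]\amalg[n])$. This idempotent thus lies in the tensor ideal, and so $\mu$ does not occur in $R([n])$.

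Let $W=\bQ^{r|r}$, and put $M\{W\}=\bigoplus_n(M([n])\otimes W^{\otimes n})_{\fS_n}$. This functor is exact. The Schur functor of $\mu$ is non-zero on $W$ unless $\mu$ contains the square \cite{BR}, so $M\mapsto M\{W\}$ kills no non-zero subquotient of $R$. Now $F\{W\}$ is a finitely generated module over the noetherian superalgebra $\bk'\otimes\Sym(\Sym^2W)$, and hence so is $R\{W\}$. Thus $R'\{W\}=R\{W\}$ for some finitely generated submodule $R'\subset R$, and then $R'=R$.
\end{proof}

We can now complete the proof of Theorem~\ref{thm:main}. The module $\bP_m\otimes K$ is noetherian. Indeed, an infinite strictly ascending chain would give one over a countable subfield of $K$, and hence one over $\bC$, contrary to \cite[Theorem~5.9]{SS}. Given $N\subset\bP_m$, we can therefore choose a finitely generated $N_0\subset N$ with $N/N_0$ torsion. Put $F=\bP_m/N_0$. It suffices to show that $F_{\rm tors}$ is noetherian.

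The module $F$ is the cokernel of the map $\Hom(Z,-)\to\Hom([m],-)$ induced by a morphism $f\colon[m]\to Z$, where $Z$ is a finite direct sum of objects of $\fG$. Choose $T$ and $g$ for $f$ as in Lemma~\ref{lem:split}, and choose $a\ne0$ such that $g$ is defined over $\bk[1/a]$. The module $F(T^*\otimes-)$ is the cokernel of the map induced by $1_T\otimes f$. After inverting $a$ it becomes projective, and in particular torsion-free. By Lemma~\ref{lem:bounded}, the module $F_{\rm tors}[1/a]$ is finitely generated over $\bk[1/a]$. It is thus killed by a single non-zero element. After replacing $a$ by a multiple, we may assume that each element of $F_{\rm tors}$ is killed by a power of $a$.

It remains to bound this power. Put $N_j=\{x\in\bP_m\mid a^jx\in N_0\}$ and $N_\infty=\bigcup_jN_j$. By $(*)$, the images of the $N_j$ in $\bP_m/a\bP_m$ stabilize. Since $N_\infty\cap a\bP_m=aN_\infty$, we get $N_\infty=N_j+aN_\infty$ for some $j$. In each degree, $N_\infty/N_j$ is then a finitely generated $\bk$-module that is divisible by $a$ and killed by a power of $a$. Hence it vanishes.

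Thus $a^j$ kills $F_{\rm tors}$. It follows that $F_{\rm tors}$ embeds into $F/a^jF$, which is noetherian by $(*)$. This proves Theorem~\ref{thm:main}.

\section{Chains of ideals}\label{sec:ideals}

The plan is to produce a sequence of operators on tensor superspace that lies in no finitely generated module modulo $p$, but which a fixed power of $p$ carries into the image of the group algebra. \emph{Until \S\ref{ss:two}, the prime $p$ is odd.}

\subsection{Bounded denominators}

Let $V=X\oplus Y$ be a free $\bZ_p$-supermodule, where $X$ is even of rank $1$ and $Y$ is odd of even rank $N\ge p-1$. Put $E(m)=\End(V^{\otimes m})$, and let $O(m)\subset E(m)$ be the image of $\bZ_p[\fS_m]$. Let $e\in E(1)$ be the projection onto $X$. We extend operators on $Y^{\otimes j}$ by zero to $V^{\otimes j}$; in particular, $1_Y=1-e$. Let $\Pi_m\in E(m)\otimes\bQ_p$ be the projection $\frac1{m!}\sum_\sigma\sigma$ onto $\Sym^mV$.

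\begin{proposition}\label{prop:denom}
There are an integer $s\ge0$ and an infinite set $\cM$ of integers $m\ge N$, all congruent to $N$ modulo $p$, such that $p^s\Pi_m\in O(m)$ for all $m\in\cM$.
\end{proposition}

\begin{proof}
\emph{Step 1: finite generation.} The idempotent $\epsilon=\frac12(1-(1\,2))$ kills $X^{\otimes2}$ and fixes $y\otimes y$ for $y\in Y$. Let $R_j$ be the image of $\bZ_p[\fS_j]$ in $\End(Y^{\otimes j})$. By (T1), its reduction modulo $p$ is the endomorphism algebra considered in \S\ref{sec:absorb}. Lift the idempotent of Proposition~\ref{prop:absorb} to an idempotent $z\in R_a$. In the quotient of $R_{a+d}$ by the ideal generated by $z\otimes\epsilon\otimes1_Y^{\otimes(d-2)}$, the idempotent $z\otimes1_Y^{\otimes d}$ is divisible by $p$, and hence is zero. So the conclusion of Proposition~\ref{prop:absorb} holds over $\bZ_p$.

Put $w_{i,l}=z\otimes1_Y^{\otimes i}\otimes e^{\otimes l}$. Let $M(m)\subset E(a+m)$ be the $O(a+m)$-bimodule generated by the $w_{i,l}$ with $i+l=m$. Let $Q(m)$ be its quotient by the sub-bimodule generated by $M(m-1)\otimes1$. Since $1=e+1_Y$, we can trade a factor $e$ for $-1_Y$ in $Q(m)$. Thus $Q(m)$ is generated by $w_{m,0}$. For $m\ge d$, it is therefore generated by $\epsilon w_{m,0}$, where $\epsilon$ acts on the last two factors. In $Q(m)$ this element equals $\epsilon w_{m-2,2}=0$.

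We conclude that every element of $M(m)$, and in particular $e^{\otimes m}\otimes z$, is a sum of elements
\begin{equation}\label{eq:gens}
h\,(w_{i,l}\otimes1^{\otimes(m-i-l)})\,h'\qquad\text{with } i+l<d \text{ and } h,h'\in O(a+m).
\end{equation}

\emph{Step 2: averaging.} Let $U$ be the enveloping algebra of $\mathfrak{gl}(V)$ over $\bQ_p$, and let $U_0$ be that of $\mathfrak{gl}(X)\oplus\mathfrak{gl}(Y)$. The $U$-invariants of $E(m)\otimes\bQ_p$ are $O(m)\otimes\bQ_p$ \cite{BR}. For $m\ge N$, the module $\Sym^mV$ is simple of dimension $2^N$. The operator $e^{\otimes m}$ lies in $\End(\Sym^mV)$. It is the tensor product of a highest weight vector and a lowest weight vector of the dual, so it generates $\End(\Sym^mV)$ as a $U$-module. We thus have a surjection
\[
U\otimes_{U_0}\bQ_p\to\End(\Sym^mV),\qquad D\otimes1\mapsto D\cdot e^{\otimes m}.
\]
By the Poincar\'e--Birkhoff--Witt theorem the source has dimension $4^N$, so this is an isomorphism.

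Hence there is a $D\in U$ such that $D\otimes1$ is a non-zero invariant. This element carries $U_0$-invariants to $U$-invariants in every module. For $m\ge N$ we have $D\cdot e^{\otimes m}=\gamma(m)\Pi_m$ with $\gamma(m)\ne0$. In the monomial basis of $\Sym^mV$, the generators of $U$ act by matrices whose entries are polynomials in $m$. Thus $\gamma$ is a polynomial.

\emph{Step 3: taking a trace.} Each $w_{i,l}$ is $U_0$-invariant. We can therefore choose $s_0$ such that $p^{s_0}D\cdot w_{i,l}\in O(a+i+l)$ whenever $i+l<d$. The action of $D$ commutes with multiplication by permutations on either side, and with $f\mapsto f\otimes1$. So \eqref{eq:gens} gives
\[
p^{s_0}D\cdot(e^{\otimes m}\otimes z)\in O(m+a)\qquad\text{for all } m.
\]
The partial supertrace over the last $a$ factors commutes with $D$ and maps $O(m+a)$ into $O(m)$. Hence
\[
p^{s_0}\operatorname{str}(z)\,\gamma(m)\,\Pi_m\in O(m)\qquad\text{for all } m\ge N.
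\]
Up to sign, $\operatorname{str}(z)$ is the rank of $z$, which is not zero. Finally, $\gamma(m)$ has the same valuation as $\gamma(N)$ whenever $m$ is $p$-adically close to $N$.
\end{proof}

\subsection{An invariant}\label{ss:invariant}

Give $X$ the standard form and $Y$ a symplectic form, and identify $E(m)$ with $T_V([2m])$. Let $\Lambda_V=B_Y\boxtimes B_X\subset T_V$. This is a module over $\fG_{\bZ_p}(1-N)$ that contains $B_V$. It is spanned by the images of matchings whose edges are colored $X$ or $Y$. For $m\ge N$, put
\[
t_m=\frac1{(m-N)!}\sum_{\sigma\in\fS_m}\sigma=\frac{m!}{(m-N)!}\,\Pi_m.
\]

Consider the part of $V^{\otimes m}$ with exactly $j$ factors from $Y$. There $\sum\sigma$ acts by zero if $j>N$. If $j\le N$, it acts by $(m-j)!$ times a sum of colored matchings with $j$ edges of color $Y$. Thus $t_m\in\Lambda_V([2m])$. For $m\in\cM$, we also have $p^st_m\in O(m)$.

Suppose first that $N=p-1$. By the second fundamental theorem for the symplectic group \cite{DP}, the ideal $\fa_Y$ over $\bF_p$ is generated by the Pfaffian of size $p+1$. With our sign conventions, this is the sum of all matchings of $p+1$ points. The number of these is $p(p-2)\cdots1$, which is divisible by $p$. Hence there are linear maps $B_Y(S)\to\bF_p$ that send every matching to $1$. We obtain linear maps
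\[
\chi\colon\Lambda_V(S)\to\bF_p[u]
\]
that send a colored matching with $j$ edges of color $Y$ to $u^j$. They are invariant under relabeling and satisfy
\begin{equation}\label{eq:chi}
\chi(\omega x)=(1+u)\chi(x).
\end{equation}
The polynomial $\chi(t_m)$ has degree at most $p-1$. If $m\equiv N\pmod p$, then its constant term is $m!/(m-N)!\equiv(p-1)!$, so it is non-zero.

\begin{proposition}\label{prop:notfg}
For any even $N\ge p-1$, no finitely generated submodule of $\Lambda_V/p\Lambda_V$ contains all the $t_m$ with $m\in\cM$.
\end{proposition}

\begin{proof}
Write $Y$ as an orthogonal sum $Y'\oplus Y''$, where $Y'$ has rank $p-1$ and $Y''$ has basis $y_1,\ldots,y_c$. Put $V'=X\oplus Y'$. Define a map of $\fU$-modules $\theta\colon\Sigma^{2c}T_V\to T_{V'}$ as follows. Regard the $2c$ added factors as $E(c)$, and take the diagonal matrix entry at $y_1\otimes\cdots\otimes y_c$. Project every other factor onto $V'$.

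The map $\theta$ kills a colored matching unless the added points are matched among themselves, so it carries $\Sigma^{2c}\Lambda_V$ into $\Lambda_{V'}$. Regard the last $c$ strands of $t_m$ as the added ones. Only the permutations that fix each of these strands survive $\theta$. Hence $\theta(t_m)$ is the element $t_{m-c}$ for $V'$. For $m\in\cM$, it follows that $P_m=\chi\theta(t_m)$ is a non-zero polynomial of degree at most $p-1$.

Suppose that a finitely generated submodule $M$ contains all these $t_m$. Then $\Sigma^{2c}M$ is finitely generated over $\fU$. By \eqref{eq:chi}, the dimension of its image under $\chi\theta$, in any one degree, is at most the number of generators. In degree $2(n-c)$, this image contains $(1+u)^{n-m}P_m$ for every $m\in\cM$ with $m\le n$. These polynomials have distinct degrees, since distinct elements of $\cM$ differ by at least $p$. This is a contradiction when $n$ is large.
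\end{proof}

\subsection{Odd primes}

We now prove Theorem~\ref{thm:ideals} for $p$ odd. It suffices to take $\bk=\bF_p$.

(a) Choose an even $N\ge p-1$ with $1-N\equiv\delta\pmod p$. Suppose that $\bP_0$ is noetherian over $\bF_p$. The module $B_V/p^{s+1}B_V$ has a finite filtration by quotients of it, and is thus noetherian too. It follows that there is a submodule $M\subset\Lambda_V$, generated by finitely many of the $t_m$, such that $p^st_m\in p^sM+p^{s+1}B_V$ for all $m\in\cM$. Dividing by $p^s$ gives $t_m\in M+p\Lambda_V$. This contradicts Proposition~\ref{prop:notfg}.

(b) Take $N=p-1$. For $m\in\cM$, choose $f_m\in\bZ_p[\fS_m]$ that acts as $p^st_m$. Suppose that $\bF_p[\fS_\infty]$ satisfies the ascending chain condition on two-sided ideals. Then so does $(\bZ/p^{s+1})[\fS_\infty]$. There is therefore a finite set $\cM_0\subset\cM$ such that every $f_m$ lies in the ideal generated by $p^{s+1}$ and the $f_j$ with $j\in\cM_0$.

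Take $m\in\cM\setminus\cM_0$. The relation expressing $f_m$ holds in $\bZ_p[\fS_n]$ for some $n$. Let it act on $V^{\otimes n}$, divide by $p^s$, and apply $\chi$. We find that $(1+u)^{n-m}\chi(t_m)$ is a linear combination of the $(1+u)^{n-j}\chi(t_j)$ with $j\in\cM_0$. This is impossible, as these are non-zero polynomials of distinct degrees.

\subsection{The prime 2}\label{ss:two}

It remains to prove Theorem~\ref{thm:ideals}(b) for $p=2$. The idempotent $\epsilon$ used above does not exist here. We instead carry out the argument for Hecke algebras at a root of unity in characteristic~$0$, and reduce modulo~$2$ at the end.

Let $\zeta$ be a primitive eighth root of unity. Put $\kappa=\bQ(\zeta)$, $\cO=\kappa[\![\pi]\!]$, and $q=\zeta+\pi$. Let $H_m$ be the Hecke algebra of $\fS_m$ over $\cO$, with $(T_i-q)(T_i+q^{-1})=0$. Let $\aug\colon H_m\to\cO$ be the character $T_i\mapsto q$.

Let $V=X\oplus Y$ have basis $v_0\in X$ and $v_1,v_2,v_3\in Y$. The generator $T$ acts on $v_0\otimes v_0$ by $q$, and on $v_i\otimes v_i$ by $-q^{-1}$ for $i>0$. For $i<j$, it acts by
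\[
T(v_i\otimes v_j)=\pm v_j\otimes v_i,\qquad
T(v_j\otimes v_i)=\pm v_i\otimes v_j+(q-q^{-1})v_j\otimes v_i,
\]
with the Koszul sign. Over the fraction field of $\cO$, the image of $H_m$ in $\End(V^{\otimes m})$ is the commutant of $U=U_q(\mathfrak{gl}(1|3))$ \cite{Mi}. Let $U_0=U_q(\mathfrak{gl}_1\oplus\mathfrak{gl}_3)$. We keep the notation $E(m)$, $O(m)$, $R_j$, and $e$, with $H_m$ in place of the group algebra. The operator $\Pi_m$ is now the idempotent attached to $\aug$.

Two facts take the place of the symmetry of the tensor product. First, $\beta=T_1^{-1}\cdots T_j^{-1}$ acts on $Y^{\otimes j}\otimes X$ by moving the last factor to the front. Since the matrix of $T$ is symmetric, it follows that
\begin{equation}\label{eq:braid}
e\otimes f=T_1^{-1}\cdots T_j^{-1}\,(f\otimes e)\,T_j^{-1}\cdots T_1^{-1}
\qquad\text{for } f\in\End(Y^{\otimes j}).
\end{equation}
Second, both $f\mapsto f\otimes1$ and the partial quantum trace $E(m+1)\to E(m)$ commute with the adjoint action of $U$. On $O(m+1)$, the partial trace is induced by an $H_m$-bimodule map $\tr\colon H_{m+1}\to H_m$. This map is defined over $\bZ[q^{\pm1}]$, sends $T_m$ to a unit of that ring, and satisfies $\tr(T_m^{-1}fT_m)=\tr(f)$ for $f\in H_m$.

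\begin{lemma}\label{lem:qdenom}
There are an integer $s\ge0$ and an infinite set $\cM$ of positive integers $m\equiv3\pmod8$ such that $\pi^s\Pi_m\in O(m)$ for all $m\in\cM$.
\end{lemma}

\begin{proof}
We go through the three steps of Proposition~\ref{prop:denom}.

\emph{Step 1.} With the operators $-T_i$, the space $Y^{\otimes j}$ is the usual tensor space of quantum $\GL_3$. Statement (T1) holds for it by \cite{DPS}. Over $\kappa$, statement (T2) and Kempf's vanishing theorem hold, and the induced module of highest weight $(4t-1)\rho$ is simple for every $t\ge1$ \cite{Do}. This module is a summand of a tensor product of exterior powers of $Y$. These exterior powers are themselves summands of tensor powers, because $\zeta^2$ has order $4>3$. The proof of Proposition~\ref{prop:absorb} thus applies, with this module for large $t$ in place of $\St_r$.

We take $\epsilon=(q-T)/(q+q^{-1})$, and lift to $\cO$ as before. By \eqref{eq:braid}, we have $M(m-1)\otimes1\subset M(m)$ and $e^{\otimes m}\otimes z\in M(m)$, and $Q(m)$ is generated by $w_{m,0}$. On the last two factors, we have in $Q(m)$
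\[
1_Y\otimes1_Y=-1_Y\otimes e=-T(e\otimes1_Y)T=T(e\otimes e)T=q^2\,e\otimes e.
\]
Hence $\epsilon w_{m,0}=0$ in $Q(m)$, and \eqref{eq:gens} follows.

\emph{Step 2.} This is unchanged, except that $\gamma(m)$ is now a Laurent polynomial in $q^m$.

\emph{Step 3.} The quantum trace of $z$ is, up to sign, a non-empty sum of powers of $q$, so it is non-zero. For $m\equiv3\pmod8$, we have $q^m=q^3(1+\pi/\zeta)^{m-3}$. For such $m$, each coefficient in the $\pi$-adic expansion of $\gamma(m)$ is therefore a polynomial in $m$. One of these polynomials is non-zero, since $\gamma(3)\ne0$. So the valuation of $\gamma(m)$ is bounded for all large $m\equiv3\pmod8$.
\end{proof}

Let $\Lambda(m)\subset E(m)$ be the set of operators that commute with $U_0$. It contains $O(m)$. The sequence of the $\Lambda(m)$ is stable under $f\mapsto f\otimes1$ and under the partial trace.

\begin{lemma}\label{lem:qchi}
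There are $\cO$-linear maps $\chi\colon\Lambda(m)\to\kappa[u]$ such that, for $f\in\Lambda(m)$ and $h,h'\in H_m$,
\[
\chi(hfh')=\aug(hh')\chi(f),\qquad
\chi(f\otimes1)(u)=\chi(f)(u)+\zeta^{-2m}u\cdot\chi(f)(\zeta^2u).
\]
For $m\in\cM$, we have $\Pi_m\in\Lambda(m)$, and $\chi(\Pi_m)$ is non-zero of degree at most $3$.
\end{lemma}

\begin{proof}
Put $H_{j,l}=H_j\otimes H_l$. The module $V^{\otimes m}$ is the direct sum, over $j+l=m$, of the modules $H_m\otimes_{H_{j,l}}(Y^{\otimes j}\otimes X^{\otimes l})$. The same holds for its dual. Since $R_j$ is the full commutant of quantum $\GL_3$, we get
\[
\Lambda(m)=\bigoplus_{j+l=m}H_m\otimes_{H_{j,l}}(R_j\otimes e^{\otimes l})\otimes_{H_{j,l}}H_m.
\]
The kernel of $H_j\to R_j$ is zero for $j\le3$, and is generated by $\sum_{w\in\fS_4}q^{\ell(w)}T_w$ otherwise \cite{Ha}. The augmentation of this element is divisible by $1+q^2+q^4+q^6$, and hence by $\pi$. We can thus define $\chi$ on the $j$th summand by
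\[
h(f\otimes e^{\otimes l})h'\mapsto\aug(h)\aug(f)\aug(h')\,u^j\bmod\pi.
\]
The first formula is clear. By \eqref{eq:braid}, moving a factor $1_Y$ to the left past $e^{\otimes l}$ contributes $\zeta^{-2l}$, and this gives the second.

Let $m\in\cM$. The operator $\Pi_m$ kills $Y^{\otimes j}\otimes X^{\otimes l}$ if $j>3$. If $j\le3$, it acts there by
\[
\binom mj_{q^2}^{-1}\sum_wq^{\ell(w)}T_w\,(\Pi_j\otimes1^{\otimes l}),
\]
where $w$ runs over the minimal coset representatives. The Gaussian binomial coefficient is a unit because $m\equiv3\pmod4$, and $\Pi_j$ is defined over $\cO$. Thus $\Pi_m\in\Lambda(m)$. Its components with $j>3$ vanish, and its component with $j=0$ is $e^{\otimes m}$.
\end{proof}

Call a sequence of two-sided ideals $I_m\subset H_m$, for $m\ge1$, a {\bf system} if $I_m\subset I_{m+1}$ and $\tr(I_{m+1})\subset I_m$. We use the same term over other coefficient rings. Since $H_{m+1}=H_m+H_mT_mH_m$, every two-sided ideal $I$ of $H_m$ satisfies
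\[
\tr(H_{m+1}IH_{m+1})\subset I+H_m\tr(I)H_m.
\]
By induction, a system that is generated in degrees $\le r$, with $r\ge2$, has $I_m=H_mI_rH_m$ for all $m\ge r$.

\begin{lemma}
There is an infinite strictly ascending chain of systems over $\kappa$.
\end{lemma}

\begin{proof}
Suppose not. Then there is no such chain over $\cO/\pi^{s+1}$ either. For $m\in\cM$, choose $f_m\in H_m$ that acts as $\pi^s\Pi_m$. For some $r\ge2$, the system $I$ generated by the $f_j$ with $j\le r$ contains every $f_m$ modulo $\pi^{s+1}$. The image of $I_r$ in $E(r)$ has the form $\pi^sL$ with $L\subset\Lambda(r)$. Hence, for $m\in\cM$ with $r\le m\le n$,
\[
\Pi_m\otimes1^{\otimes(n-m)}\in H_n(L\otimes1^{\otimes(n-r)})H_n+\pi O(n).
\]
By Lemma~\ref{lem:qchi}, the image of the right side under $\chi$ has dimension at most $r+1$. The image of the left side is a non-zero polynomial of degree between $n-m$ and $n-m+3$. These degrees are distinct for distinct $m$, which is a contradiction when $n$ is large.
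\end{proof}

We can now finish. Intersect the systems in such a chain with the Hecke algebras over $\bZ[\zeta]$, and reduce modulo the prime $1-\zeta$. This preserves the dimension of every ideal. We therefore get an infinite strictly ascending chain of systems in the algebras $\bF_2[\fS_m]$.

Any system satisfies $I_{m+1}\cap\bF_2[\fS_m]=I_m$, because $\tr(fT_m)=f$ for $f\in\bF_2[\fS_m]$. A system is thus determined by the two-sided ideal $\bigcup_mI_m$ of $\bF_2[\fS_\infty]$. These ideals form the required chain, and the proof of Theorem~\ref{thm:ideals} is complete.

\end{document}
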